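\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Affine Kostka--Foulkes polynomials and rigged walls]
{Kostka--Foulkes polynomials for affine Lie algebras\\
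and combinatorics of rigged walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a positive combinatorial formula for Lusztig's $t$-analogue of
weight multiplicity for the affine Lie algebras $A_{N-1}^{(1)}$ and
$C_N^{(1)}$. It holds for every rank, every level and every pair of
dominant weights. The objects counted are walls of colored blocks that
lie over paths of dominant weights of the level-rank dual algebra and
carry integer labels called riggings. The affine Kostka--Foulkes
polynomial is the generating function, by an explicit charge, of the
rigged walls from which no $\delta$ can be removed.
\end{abstract}

\maketitle

\section*{Introduction}

To each pair of dominant weights of a simple Lie algebra, Lusztig
\cite{Lu} attached a polynomial whose value at $t=1$ is a weight
multiplicity. It is defined by an alternating sum, yet its coefficients
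are nonnegative, and one would like to know what they count. In type $A$
these are the {\it Kostka--Foulkes polynomials}, and there are two
classical answers: the {\it charge} of Lascoux and Sch\"utzenberger
\cite{LS} and the {\it rigged configurations} of Kirillov and Reshetikhin
\cite{KR}. For other finite classical types, formulas in terms of energy
functions were found recently by Choi, Kim and Lee \cite{CKL} and by
Gerber, Ion, Lecouvey and Lenart \cite{GILL}.

The same alternating sum makes sense for an affine Lie algebra. Viswanath
\cite{Vi} studied these {\it affine Kostka--Foulkes polynomials} and
computed them for simply-laced basic representations. Sharma and
Viswanath treated the twisted basic representations \cite{SV1} and gave
an analytic formula for $A_1^{(1)}$ at every level \cite{SV2}. Braverman
and Finkelberg \cite{BF} conjectured that the polynomials describe the
intersection cohomology of Uhlenbeck spaces; for type $A$, see \cite{Na}
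and the announcement \cite{MN}. Slofstra \cite{Sl} proved that their
coefficients are nonnegative, using Lie algebra cohomology. Feigin and
Makhlin \cite{FM} found a combinatorial formula for the related affine
Hall--Littlewood functions of type $A$. What has been missing is an
affine counterpart of \cite{LS} or \cite{KR}: a finite set with a
statistic whose generating function is the polynomial itself. To our
knowledge, no such formula was known at general level, even for
$A_1^{(1)}$.

We take the notion of a reduced wall from Kang's {\it Young walls} \cite{Ka}. Kang lifts a
path in a perfect crystal to a wall of colored blocks, one column for
each entry of the path. The lift is not unique, because a $\delta$-column
can be inserted without changing the path. He works in the larger space
of all proper walls, and recovers the crystal as the set of {\it reduced}
walls, from which no $\delta$ can be removed.

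Our aim is to solve the problem above for $A_{N-1}^{(1)}$ and $C_N^{(1)}$
in terms of similar objects. At level $k$ we consider paths of level $N$
dominant weights of $A_{k-1}^{(1)}$ or $C_k^{(1)}$, lift them to walls,
and attach $N$ integers, the {\it riggings}, to each column. The freedom
to insert $\delta$'s lets us write the sum over all walls in terms of
vertex operators and evaluate it. Removing the $\delta$'s afterwards
cancels exactly the unwanted infinite products. The result is
\[
K_{\La M}(t)=\sum_{Y\in\Y(\La,M)}t^{c(Y)},
\]
where $\Y(\La,M)$ is an explicit finite set of {\it reduced rigged
walls} (Theorem~\ref{thm:main}). We do not treat the other affine types,
and we do not construct a bijection from $\Y(\La,M)$ to a weight space of
the crystal.

Several ingredients come from earlier work. The weight of a wall is a
fermionic form in the sense of \cite{KR,HKOTY}. The factorization in
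Lemma~\ref{lem:split} is due to Mozgovoy \cite{Mo}, and its factors are
sums of the kind introduced by Hua \cite{Hua} and Hausel \cite{Ha}. In
type $A$, these papers together with \cite{Na,MN} suggest a formula with
signs. To remove the signs we prove an ``$M=N$'' identity for every
symmetrizable Cartan matrix (Theorem~\ref{thm:cancel}). Di Francesco and
Kedem \cite{DK1,DK2} proved such identities in finite type, and the
operators in Lemma~\ref{lem:one} form their quantum $Q$-system of rank
one. Our reduction to rank one is what allows affine matrices. The
vertex operator manipulations follow \cite{Bo,BBNV}.

Section 1 puts the polynomials in coordinates. Sections 2 and 3 introduce
walls and riggings and carry out the removal of $\delta$'s. In Section 4
we show that the improper walls cancel, and in Section 5 we sum over all
walls. Section 6 contains the main theorem and some examples.

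\section{Affine Kostka--Foulkes polynomials}

Let $N\ge2$ and let $\g$ be the affine Lie algebra $A_{N-1}^{(1)}$
({\it type A}) or $C_N^{(1)}$ ({\it type C}), with Weyl group $W$, Weyl
vector $\rho$ and null root $\delta$ \cite{Kac}. Set
\[
\Pi_t=\prod_{\alpha>0}(1-te^{-\alpha})^{\mult\alpha}.
\]

\begin{defi}
For dominant integral weights $\La$ and $M$, the {\it affine
Kostka--Foulkes polynomial} $K_{\La M}(t)$ is the coefficient of
$e^{M+\rho}$ in $\Pi_t^{-1}\sum_{w\in W}\varepsilon(w)e^{w(\La+\rho)}$.
\end{defi}

By the Weyl--Kac formula, $K_{\La M}(1)=\dim V(\La)_M$. We assume that
$\La$ has level $k\ge1$ and that $\La-M$ lies in the root lattice; the
other cases are trivial. Put $q=e^{-\delta}$ and
$e^{-\alpha_a}=x_{a+1}/x_a$ for $1\le a<N$. In type A put
$e^{-\alpha_0}=qx_1/x_N$. In type C put $e^{-\alpha_N}=x_N^{-2}$ and
$e^{-\alpha_0}=qx_1^2$.

We encode the pair $(\La,M)$ by the coefficient $d$ of $\alpha_0$ in
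$\La-M$ and two vectors $\la,\mu\in\Z^N$ with
$\la_a-\la_{a+1}=\La(\alpha_a^\vee)$ and
$\mu_a-\mu_{a+1}=M(\alpha_a^\vee)$ for $a<N$. They are normalized as
follows, where $|\la|=\sum\la_a$.
\begin{itemize}
\item[(A)] Rotating the Dynkin diagram does not change $K_{\La M}$, so we
may assume $M(\alpha_0^\vee)>0$. Choose $k>\mu_1\ge\dots\ge\mu_N\ge0$ and
$|\la|=|\mu|$. Then $\la_1\ge\dots\ge\la_N\ge\la_1-k$.
\item[(C)] Take $\la_N=\La(\alpha_N^\vee)$ and $\mu_N=M(\alpha_N^\vee)$.
Then $\la,\mu$ are partitions with parts at most $k$, and $|\la|-|\mu|$
is even.
\end{itemize}
We write $K^d_{\la\mu}=K_{\La M}$. Replacing $M$ by $M-\delta$ increases
$d$ by one.

Let $\kappa=N+k$. Let $h=\kappa$ in type A and $h=2\kappa+2$ in type C.
For an integer vector $l$, let $\Orb(l)$ be the set of vectors
$l'=\sigma(l+h\gamma)$, where $\gamma$ is an integer vector. In type A,
$\sigma$ is a permutation and $\gamma$ has sum zero. In type C, $\sigma$
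is a signed permutation. For the vectors $l$ below, $\sigma$ is
determined by $l'$, and we put $\varepsilon(l')=\det\sigma$ and
$\deg l'=(\|l'\|^2-\|l\|^2)/2h$. With $\bar\la_a=\la_a+N+1-a$, and
likewise for $\bar\mu$, the description of $W$ in \cite[Ch.~6]{Kac} gives
\begin{equation}\label{eq:K}
\sum_d K^d_{\la\mu}(t)\,q^d
=[x^{\bar\mu}]\ \Pi_t^{-1}\sum_{l\in\Orb(\bar\la)}\varepsilon(l)\,q^{\deg l}x^l .
\end{equation}

We also use the algebra $\tilde\g=A_{\kappa-1}^{(1)}$ or
$C_\kappa^{(1)}$, in variables $\xi_1,\dots,\xi_\kappa$. For its positive
real roots $\beta$, the monomials $e^{-\beta}$ are
\[
q^n\xi_j/\xi_i,\qquad q^{n+1}\xi_i/\xi_j\qquad(i<j,\ n\ge0),
\]
together, in type C, with $q^n\xi_i\xi_j$ and $q^{n+1}/(\xi_i\xi_j)$ for
$i\le j$, $n\ge0$. The imaginary roots have multiplicity $\kappa-1$ in
type A and $\kappa$ in type C. The denominator identity for $\tilde\g$
reads
\begin{equation}\label{eq:den}
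R:=\prod_{\beta>0}(1-e^{-\beta})^{\mult\beta}
=\sum_{\pi\in\Orb(1,2,\dots,\kappa)}\varepsilon(\pi)\,q^{\deg\pi}
\prod_{i=1}^\kappa\xi_i^{\,i-\pi_i}.
\end{equation}
From now on we identify $x_a=\xi_{\bar\mu_a}^{-1}$. The positive real
roots of $\g$ are then those of $\tilde\g$ that involve only the
variables $\xi_{\bar\mu_a}$.

Finally, for $p\in\Z$ and $m\in\N=\Z_{\ge0}$ we put
$\qb{p+m}{m}_t=(t^{p+1};t)_m/(t;t)_m$. The $q$-binomial theorem gives
\begin{gather}
\sum_{m\ge0}\qb{p+m}{m}_t z^m=\frac1{(z;t)_{p+1}},\label{eq:gen}\\
\qb{p+m}{m}_t=\sum_{m'+m''=m}
\frac{t^{pm''}}{(t;t)_{m'}\,(t^{-1};t^{-1})_{m''}}.\label{eq:split}
\end{gather}

\section{Walls and paths}

The set of {\it colors} is $I=\Z/k\Z$ in type A and $I=\{0,1,\dots,k\}$
in type C. Put $n_b=1$ for $b\in I$, except that $n_0=n_k=2$ in type C.
For $r\in\Z^I$ write $\tilde r_b=n_br_b$ and define
\[
(Cr)_b=\sum_{b'=b\pm1\in I}(\tilde r_b-\tilde r_{b'}),\qquad
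Q(r)=\frac12\sum_{b=1}^k(\tilde r_b-\tilde r_{b-1})^2 .
\]
Then $C$ is the Cartan matrix of $A_{k-1}^{(1)}$ or $C_k^{(1)}$, with
$C=0$ in type A when $k=1$. The form $(r,r')=\sum_bn_br_b(Cr')_b$ is
symmetric, $Q(r)=\frac12(r,r)\in\N$, and $\sum_b(Cr)_b=0$. The kernel of
$C$ is spanned by $\dot\delta=(1,\dots,1)$ in type A and by
$\dot\delta=(1,2,\dots,2,1)$ in type C. Inequalities between vectors are
meant coordinatewise.

We attach three vectors $u,w,v\in\Z^I$ to $(\la,\mu,d)$. Let $u_b$ and
$w_b$ be the numbers of entries of $\la$ and $\mu$, respectively, that
equal $b$ in $I$. Define $\phi:\Z\to\Z$ by $\phi(0)=0$ and
$\phi(n+1)-\phi(n)=\lfloor n/k\rfloor+1$, so that $\phi(n)=\max(n,0)$ for
$|n|\le k$. Then $v=v(d)$ is given by
\begin{equation}\label{eq:v}
\tilde v_b=n_kd+\sum_{a=1}^N\bigl(\phi(\la_a-b)-\phi(\mu_a-b)\bigr)
\qquad(0\le b\le k).
\end{equation}
Since $\phi(n)-\phi(n-k)=n$, we have $\tilde v_0-\tilde v_k=|\la|-|\mu|$.
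Hence $v$ is a well-defined element of $\Z^I$ in both types. Also
$v(d+1)=v(d)+\dot\delta$, and taking differences in \eqref{eq:v} gives
$u=w-Cv$.

\begin{defi}\hfill

(a) A {\it wall} is a sequence $Y=(r_1\ge r_2\ge\cdots)$ in $\N^I$ that
is eventually zero. Its $j$-th {\it column} consists of $r_{j,b}$ blocks
of color $b$ for each $b$. Its {\it content} is $|Y|=\sum_jr_j$, and its
{\it steps} are $m_j=r_j-r_{j+1}$.

(b) The {\it path} of $Y$ is the sequence
$\bp_j=(p_{j,b})_{b\in I}=w-C(r_1+\dots+r_j)$, $j\ge0$.

(c) The wall $Y$ is {\it proper} if $\bp_j\ge0$ for all $j$.
\end{defi}

The path of a proper wall of content $v(d)$ consists of level $N$
dominant weights for $C$. It starts at $w$ and is eventually equal to
$u$, which plays the part of the ground state. For every wall,
\begin{equation}\label{eq:second}
\bp_{j-1}-2\bp_j+\bp_{j+1}=Cm_j .
\end{equation}
So, as for Young walls, the path determines each step up to a multiple of
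$\dot\delta$. The {\it weight} of a wall, proper or not, is
\begin{equation}\label{eq:Phi}
\Phi(Y)=t^{\sum_jQ(r_j)}\prod_{j\ge1}\prod_{b\in I}
\qb{p_{j,b}+m_{j,b}}{m_{j,b}}_{t^{n_b}} .
\end{equation}

\section{Reduced rigged walls}

Let $Y$ be a proper wall and let $j\ge1$. The entries of $\bp_j$ add up
to $N$. We give the $j$-th column $N$ {\it slots} $a=1,\dots,N$. The
first $p_{j,0}$ slots have color $0$, the next $p_{j,1}$ have color $1$,
and so on. Write $b_j(a)$ for the color of slot $a$.

\begin{defi}
A {\it rigged wall} is a proper wall together with integers $f_j(a)$,
called {\it riggings}, such that $0\le f_j(a)\le m_{j,b_j(a)}$ and $f_j$
is weakly decreasing along the slots of each color. The {\it gap} of a
slot is $g_j(a)=m_{j,b_j(a)}-f_j(a)$. The {\it charge} of a rigged wall
is
\[
c(Y)=\sum_jQ(r_j)+\sum_{j,a}n_{b_j(a)}f_j(a).
\]
\end{defi}

Gaussian binomials count partitions in a box. Hence the sum of $t^c$ over
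all riggings of a proper wall $Y$ is $\Phi(Y)$.

\begin{defi}\hfill

(a) The $j$-th column of a rigged wall {\it has a removable $\delta$} if
$m_j\ge\dot\delta$ and one of the following holds:
\begin{itemize}
\item[(R1)] $g_j(a)\ge\dot\delta_{b_j(a)}$ for every slot $a$;
\item[(R2)] (type A only) exactly one slot has gap $0$, and no earlier
slot has gap $1$.
\end{itemize}

(b) A rigged wall is {\it reduced} if no column has a removable $\delta$.
We denote by $\Y(\La,M)=\Y^d_{\la\mu}$ the finite set of reduced rigged
walls of content $v(d)$.
\end{defi}

Set $\Xi=(q;q)_\infty(tq;q)_\infty$ in type A and $\Xi=(q;q)_\infty$ in
type C.

\begin{prop}\label{prop:reduce}
We have
\[
\sum_dq^d\sum_{\substack{Y\ \mathrm{proper}\\|Y|=v(d)}}\Phi(Y)
=\frac1\Xi\sum_dq^d\sum_{Y\in\Y^d_{\la\mu}}t^{c(Y)} .
\]
\end{prop}

\begin{proof}
The left side counts all rigged walls. To {\it insert a $\delta$ at $j$}
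is to add $\dot\delta$ to each of $r_1,\dots,r_j$. This adds $\dot\delta$
to $m_j$ and $j$ to $d$. It does not change the other steps, the path, or
any $Q(r_i)$. Hence the operations below act on different columns
independently.

First insert a $\delta$ at $j$ and keep the riggings. This operation is
injective and preserves the charge. Its image consists of the rigged
walls with $m_j\ge\dot\delta$ that satisfy (R1) at $j$. Let $S$ be the
set of rigged walls that lie in none of these images. Every rigged wall
arises from a unique element of $S$ by a unique multiset of insertions.
This gives the factor $1/(q;q)_\infty$ and settles type C.

In type A we claim that every column of an element of $S$ has a slot of
gap $0$. There is a color $b$ with $p_{j,b}>0$ at which $m_{j,b}$ is
minimal. This is clear if $m_j$ is constant. Otherwise choose a minimal
$b$ next to a larger value; then $(Cm_j)_b<0$, so $p_{j,b}>0$ by
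\eqref{eq:second}. If all gaps were positive, we would get $m_{j,b}\ge1$,
hence $m_j\ge\dot\delta$ and (R1). This proves the claim.

Now define a second operation on $S$. Insert a $\delta$ at $j$ and add
$1$ to the rigging of the first slot of gap $0$. Gaps weakly increase
within a color, so this slot is the first of its color and the result is
a rigged wall. The chosen gap stays $0$ and all other gaps in the column
increase by $1$. So the result lies in $S$ and satisfies
$m_j\ge\dot\delta$ and (R2).

Conversely, suppose that $m_j\ge\dot\delta$ and (R2) hold. Remove a
$\delta$ at $j$ and subtract $1$ from the rigging of the slot of gap $0$.
We get an element of $S$ in which that slot is the first of gap $0$. Thus
the second operation is injective, with image as described, and it
increases the charge by $1$. It gives the factor $1/(tq;q)_\infty$, and
the walls in none of its images are the reduced ones.
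\end{proof}

\section{Cancellation of improper walls}

In this section $C$ may be any symmetrizable generalized Cartan matrix,
with positive integers $n_b$ such that $n_bC_{bb'}=n_{b'}C_{b'b}$. We put
$Q(r)=\frac12(r,r)$ and define walls, paths and $\Phi$ as in Section 2.
We begin with rank one. For $f,g\in\Z^J$ write
$\langle f|g\rangle=\sum_{i,j=1}^J\min(i,j)f_ig_j$.

\begin{lem}\label{lem:one}
Let $J\ge1$, let $L',L''\in\N^J$, and let $p,\Delta\in\Z$ satisfy
$p<0\le p+\Delta$. For $m\in\N^J$ put
\begin{equation}\label{eq:pj}
p_j=j\Delta+\sum_{i=1}^J\min(i,j)(L'_i+L''_i-2m_i).
\end{equation}
Then
\[
\sum_{m:\ p_J=p}t^{\langle m|m-L'\rangle}\prod_{j=1}^J\qb{p_j+m_j}{m_j}_t=0 .
\]
\end{lem}

\begin{proof}
Write $t=\omega^4$. Define continuous operators on
$\Q(\omega)((T^{-1}))$ by
\[
A_0T^n=\omega^{2n+1}T^n,\qquad A_1T^n=T^{n+1},\qquad
A_{j+1}=(\omega^{-2}A_j^2-1)A_{j-1}^{-1}.
\]
By induction, $A_j$ raises the degree of each nonzero series by exactly
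$j$, is invertible, and satisfies $A_jA_{j+1}=\omega^2A_{j+1}A_j$.

{\it Step 1: each $A_j$ preserves $\Q(\omega)[T]$.} Put
$Z_j=A_j^{-1}(A_{j-1}+\omega^2A_{j+1})$. We have
$A_jA_{j+2}=\omega^2A_{j+1}^2-1$. It follows that $A_{j+1}A_jZ_j$ and
$A_{j+1}A_jZ_{j+1}$ both equal
$\omega^{-2}A_j^2+\omega^2A_{j+1}^2-1$. So $Z_j=Z_1$ for all $j\ge1$. Now
\[
Z_1T^n=\omega^{-2n-1}T^{n+1}+(\omega^{1+2n}-\omega^{1-2n})T^{n-1},
\]
and the last coefficient vanishes for $n=0$. Hence $Z_1$ preserves
polynomials. By induction, so does
$A_{j+1}=\omega^{-2}(A_jZ_1-A_{j-1})$.

{\it Step 2: an expansion.} Put $[a,b]_j=\omega^{-ab}A_j^aA_{j+1}^b$, so
that
\[
[a,b]_j[a',b']_j=\omega^{ab'-a'b}[a+a',b+b']_j .
\]
For $j\ge1$ we have $A_{j+1}=(1-U)B$, where $U=\omega^2A_j^{-2}$ lowers
degrees, $B=[-1,2]_{j-1}$ and $BU=tUB$. Therefore
$A_{j+1}^{-n}=B^{-n}(U;t)_n^{-1}$ for all $n\in\Z$. By \eqref{eq:gen},
for all integers $a$ and $p_j$,
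\begin{equation}\label{eq:mut}
[a,-p_j-1]_j=\sum_{m\ge0}\omega^{-2mp_j}\qb{p_j+m}{m}_t
[p_j+1,\ a-2p_j-2-2m]_{j-1}.
\end{equation}

{\it Step 3.} Consider the operator
\[
\Theta=A_1^{L''_1}\cdots A_J^{L''_J}\;[p+\Delta+1,-p-1]_J\;
A_J^{L'_J}\cdots A_1^{L'_1}.
\]
All exponents are nonnegative, so $\Theta\cdot1$ is a polynomial. For
$j=J,\dots,1$ in turn, absorb the two powers of $A_j$ into the middle
factor and apply \eqref{eq:mut}. This gives
\[
\Theta=\sum_{m\in\N^J}\omega^{e(m)}\prod_{j=1}^J\qb{p_j+m_j}{m_j}_t\
[p_1+1,-p_0-1]_0 .
\]
Here the $p_j$ are defined by $p_J=p$, $p_{J+1}=p+\Delta$ and
$p_{j-1}=2p_j-p_{j+1}+2m_j-L'_j-L''_j$, and
\[
e(m)=-\sum_{j=1}^J\bigl(2m_jp_j+(p_j+1)(L''_j-L'_j)\bigr).
\]
We have $[a,b]_0\cdot1=\omega^{a(b+1)}T^b$. So the coefficient of
$T^{-1}$ in $\Theta\cdot1$, which is zero, is the sum of the coefficients
above over those $m$ with $p_0=0$.

These are exactly the $m$ for which \eqref{eq:pj} gives $p_J=p$, and for
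them the two definitions of $p_j$ agree. They all have the same value of
$\sum jm_j$. Substituting \eqref{eq:pj}, we find that
$e(m)-4\langle m|m-L'\rangle$ is constant on them. The lemma follows.
\end{proof}

\begin{thm}\label{thm:cancel}
If $w\ge0$ and $w-Cv\ge0$, then the sum of $\Phi(Y)$ over the improper
walls of content $v$ is zero.
\end{thm}

\begin{proof}
An improper wall of content $v$ has a largest index $J\ge1$ with
$\bp_J\not\ge0$. Group these walls according to $J$ and $(r_j)_{j>J}$.
These data determine $\bp_j$ for all $j\ge J$. A group is parametrized by
all $(m_1,\dots,m_J)$ with a prescribed value of $\sum_{j\le J}jm_j$. We
show that each group contributes zero.

Choose $b$ with $p_{J,b}<0$, and note that $p_{J+1,b}\ge0$. Put
$\Delta=\bp_{J+1}-\bp_J=-Cr_{J+1}$. Within the group,
\begin{gather*}
\bp_j=w+j\Delta-\sum_{i\le J}\min(i,j)\,Cm_i\qquad(j\le J),\\
\sum_jQ(r_j)=\frac12\sum_{i,j\le J}\min(i,j)(m_i,m_j)+\text{const},
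\end{gather*}
and the binomials with $j>J$ are constant. Expand each binomial with
$j\le J$ and color $b'\ne b$ by \eqref{eq:split}, and fix all the
resulting $m'_{j,b'}$ and $m''_{j,b'}$. Put
\[
L'_j=-\sum_{b'\ne b}C_{bb'}m'_{j,b'},\qquad
\hat L_j=-\sum_{b'\ne b}C_{bb'}m''_{j,b'},\qquad
L''_j=\hat L_j+\delta_{j1}w_b .
\]
These numbers are nonnegative.

It remains to sum over $m=(m_{j,b})_{j\le J}$. For $1\le j\le J$ the
number $p_{j,b}$ is given by \eqref{eq:pj} with $\Delta_b$ in place of
$\Delta$, and the constraint on $m$ fixes $p_{J,b}$. Up to constants, the
quadratic form contributes $t^{n_b\langle m|m-L'-\hat L\rangle}$. The
factors $t^{n_{b'}p_{j,b'}m''_{j,b'}}$ from \eqref{eq:split} contribute
$t^{n_b\langle m|\hat L\rangle}$, because $n_{b'}C_{b'b}=n_bC_{bb'}$. So
the sum is a multiple of the sum in Lemma~\ref{lem:one}, with $t^{n_b}$
in place of $t$. Hence it vanishes.
\end{proof}

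In the excluded case $C=0$ (type A, $k=1$) every wall is proper, so the
conclusion holds there too.

\section{The sum over all walls}

We return to the setting of Section 2. For $1\le b\le k$ put
\[
i_b(\la)=b+\sum_{a=1}^N\lceil(b-\la_a)/k\rceil .
\]
By \eqref{eq:v},
\begin{equation}\label{eq:diff}
\tilde v_b-\tilde v_{b-1}=i_b(\la)-i_b(\mu).
\end{equation}
The numbers $i_b=i_b(\mu)=b+\#\{a\mid\mu_a<b\}$ form the complement of
$\{\bar\mu_a\}$ in $\{1,\dots,\kappa\}$. Exactly $w_0$ of the $\bar\mu_a$
lie before $i_1$, and $w_b$ of them lie between $i_b$ and $i_{b+1}$.
After $i_k$ there are $w_k$ of them in type C and none in type A. Put
\[
y_b=\xi_{i_b},\qquad
z^r=q^{r_k}\prod_{b=1}^ky_b^{\tilde r_{b-1}-\tilde r_b}\quad(r\in\Z^I),
\]
and define the following sums over all walls:
\[
F_w=\sum_Y\Phi(Y)z^{|Y|},\qquad
H_w(s)=\sum_Y\frac{s^{\sum_jQ(r_j)-\sum_bw_b\tilde r_{1,b}}}
{\prod_{j,b}(s^{n_b};s^{n_b})_{m_{j,b}}}\,z^{|Y|}.
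\]
All series below are formal power series in the monomials $e^{-\beta}$,
where $\beta$ runs over the simple roots of $\tilde\g$.

\begin{lem}[cf.\ \cite{Mo}]\label{lem:split}
We have $F_w=H_0(t)\,H_w(t^{-1})$.
\end{lem}

\begin{proof}
Apply \eqref{eq:split} to every binomial in \eqref{eq:Phi}. The steps
$m'_j$ and $m''_j$ define two walls with $r_j=r'_j+r''_j$, and
\[
\sum_{j,b}n_bm''_{j,b}p_{j,b}=\sum_bw_b\tilde r''_{1,b}-\sum_j(r''_j,r_j).
\]
Since $Q(r_j)-(r''_j,r_j)=Q(r'_j)-Q(r''_j)$, the sum factors as claimed.
\end{proof}

Consider the symmetric functions in an alphabet $X$ over $\Q(s^{1/2})$.
The Hall--Littlewood functions $P_\nu$ satisfy
$\langle P_\nu,P_\theta\rangle=\delta_{\nu\theta}/b_\nu$, where
$b_\nu=\prod_j(s;s)_{m_j(\nu)}$ and $m_j(\nu)$ is the multiplicity of $j$
in $\nu$ \cite[Ch.~III]{Mac}. We use plethystic notation, with
$\Exp[A]=\sum_nh_n[A]$. Let $\E$ be the degree operator and put
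\[
\Gamma_-[A]f=\Exp[(1-s)AX]\,f,\qquad \Gamma_+[A]f=f[X+A].
\]
These two operators are adjoint, and
\begin{equation}\label{eq:comm}
\Gamma_+[B]\,\Gamma_-[A]=\Exp[(1-s)AB]\;\Gamma_-[A]\,\Gamma_+[B].
\end{equation}
Put $V[a]=\Gamma_-[a]\Gamma_+[a]$, and consider the two alphabets
\[
a_\circ=s^{1/2}/(1-s),\qquad a_\bullet=-s^{-1/2}.
\]

\begin{lem}\label{lem:HL}\hfill

{\rm (a)} $V[a_\circ]P_\theta
=b_\theta^{-1}\sum_\nu s^{\frac12\sum_j(\nu'_j-\theta'_j)^2}P_\nu$.

{\rm (b)} The degree-preserving part of $V[a_\bullet]$ acts on $P_\nu$ by
$s^{-\ell(\nu)}$.

{\rm (c)} $\Omega:=\Exp[(1-s)e_2[X]]=\sum_{\nu'\ \mathrm{even}}c_\nu P_\nu$,
where $c_\nu=\prod_j(s;s^2)_{m_j(\nu)/2}$.
\end{lem}

\begin{proof}
(a) Warnaar's identity \cite[Theorem 1.1]{Wa}, with both alphabets scaled
by $s^{1/2}$, states that
\[
\sum_{\nu,\theta}s^{\frac12\sum_j(\nu'_j-\theta'_j)^2}P_\nu[X]P_\theta[X']
=\Exp[s^{1/2}X+s^{1/2}X'+(1-s)XX'].
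\]
The right side is $V[a_\circ]$ applied to the Cauchy kernel
$\Exp[(1-s)XX']=\sum_\theta b_\theta P_\theta[X]P_\theta[X']$.

(b) In $n$ variables $X_i$, the operator sends $f$ to the constant term
in $\zeta$ of
$f[X-\zeta^{-1}]\prod_i(1-\zeta X_i/s)/(1-\zeta X_i)$. By partial
fractions this is $s^{-n}(1+(s-1)D)f$, where
\[
Df=\sum_i\prod_{j\ne i}\frac{sX_i-X_j}{X_i-X_j}\,f|_{X_i=0}.
\]
This is Macdonald's operator with his first parameter set to zero. Its
eigenvalue on $P_\nu$ is $\sum_{i=\ell(\nu)+1}^ns^{n-i}$
\cite[VI.4]{Mac}, which gives (b).

(c) This is \cite[III.5, Example 3]{Mac}.
\end{proof}

Let $\CT$ denote the constant term in $x_1,\dots,x_N$.

\begin{prop}\label{prop:all}
We have $F_w=\Xi^{-1}\CT\,(R/\Pi_t)$.
\end{prop}

\begin{proof}
Put $a_i=a_\circ$ for $i\in\{i_1,\dots,i_k\}$ and $a_i=a_\bullet$ for
$i\in\{\bar\mu_a\}$. Consider the product, taken from left to right,
\[
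G=\prod_{i=1}^\kappa\xi_i^{\E}\,V[a_i]\,\xi_i^{-\E}
=\prod_{i=1}^\kappa\Gamma_-[a_i\xi_i]\,\Gamma_+[a_i/\xi_i].
\]
Let $\mathcal Z=\Tr(Gq^\E)$ in type A and
$\mathcal Z=\langle\Omega,Gq^{\E/2}\Omega\rangle$ in type C. We compute
$\mathcal Z$ in two ways.

{\it Step 1: $\CT\mathcal Z=H_w(s)$.} Taking $\CT$ replaces each
$V[a_\bullet]$ by its degree-preserving part. Now expand in the basis
$P_\nu$. Let $\nu^{b-1}$ and $\nu^b$ be the partitions to the left and
right of the $b$-th factor $V[a_\circ]$. In type A we have $\nu^0=\nu^k$.
In type C the conjugates of $\nu^0$ and $\nu^k$ are even. Such sequences
correspond to walls through $(\nu^b)'_j=\tilde r_{j,b}$.

By Lemma~\ref{lem:HL}, the factors $V[a_\circ]$ give $s^{\sum_jQ(r_j)}$,
and the factors $V[a_\bullet]$ give $s^{-\sum_bw_b\tilde r_{1,b}}$. The
powers of $q$ and $y_b$ give $z^{|Y|}$. A color with $n_b=1$ gives
$1/b_{\nu^b}$, and a color with $n_b=2$ gives
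$c_{\nu^b}/b_{\nu^b}=\prod_j(s^2;s^2)_{m_{j,b}}^{-1}$. The product is the
term of $Y$ in $H_w(s)$.

{\it Step 2: a product formula.} Put $A=\sum a_i\xi_i$ and
$B=\sum a_i/\xi_i$. By \eqref{eq:comm},
\[
G=\Exp\Bigl[(1-s)\sum_{i<j}a_ia_j\xi_j/\xi_i\Bigr]\Gamma_-[A]\,\Gamma_+[B].
\]
Moving $\Gamma_-[A]$ once around the trace replaces $A$ by $qA$ and
produces the factor $\Exp[(1-s)qAB]$. Iterating, we get
\[
\Tr(\Gamma_-[A]\Gamma_+[B]q^\E)=\Exp\Bigl[\frac{q+(1-s)qAB}{1-q}\Bigr].
\]

For type C, let
$\mathcal W(A)=\langle\Omega,\Gamma_-[A]q^{\E/2}\Omega\rangle$. From the
definition of $\Omega$,
\[
\Gamma_+[B]q^{\E/2}\Omega=\Exp[(1-s)qe_2[B]]\;\Gamma_-[qB]q^{\E/2}\Omega .
\]
Use this relation with $q=1$ on the left of the scalar product, and then
as it stands on the right. We obtain
$\mathcal W(A)=\Exp[(1-s)(1+q)e_2[A]]\,\mathcal W(qA)$, so that
\[
\mathcal W(A)=\Exp\Bigl[\frac{(1-s)e_2[A]}{1-q}\Bigr]\mathcal W(0).
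\]
By Lemma~\ref{lem:HL}(c) and the $q$-binomial theorem,
$\mathcal W(0)=\Exp\bigl[\frac{q}{(1+s)(1-q)}\bigr]$. Therefore
\begin{align*}
\langle\Omega,\Gamma_-[A]\Gamma_+[B]q^{\E/2}\Omega\rangle
&=\Exp[(1-s)qe_2[B]]\,\mathcal W(A+qB)\\
&=\Exp\Bigl[\frac{q/(1+s)+(1-s)(e_2[A]+qAB+qe_2[B])}{1-q}\Bigr].
\end{align*}

In both types, $\mathcal Z$ is $\Exp$ of a linear combination of the
monomials $e^{-\beta}$, where $\beta$ is a positive root of $\tilde\g$.
The coefficients are:
\begin{itemize}
\item $(1-s)a_ia_j$ for a real root involving $\xi_i$ and $\xi_j$,
$i\ne j$;
\item $(1-s)e_2[a_i]$ for a real root involving only $\xi_i$;
\item $\chi(s)+\sum_i(1-s)a_i^2$ for $q^n$, where $\chi(s)=1$ in type A
and $\chi(s)=1/(1+s)$ in type C.
\end{itemize}
Explicitly,
\begin{gather*}
(1-s)a_\bullet^2=(1-s)e_2[a_\bullet]=s^{-1}-1,\qquad
(1-s)a_\bullet a_\circ=-1,\\
(1-s)a_\circ^2=\frac s{1-s},\qquad (1-s)e_2[a_\circ]=\frac{s^2}{1-s^2}.
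\end{gather*}

{\it Step 3.} Take $s=t^{-1}$ in this formula and multiply by $H_0(t)$.
The latter is given by the same formula with $s=t$ and the factors
$V[a_\bullet]$ omitted, and it does not involve the $x_a$. Note that
\[
\frac{t^n}{1-t^n}+\frac{t^{-n}}{1-t^{-n}}=-1 .
\]
Hence in the product a real root has coefficient $t-1$ if it is a root of
$\g$, and $-1$ otherwise. The coefficient of $q^n$ is
$N(t-1)-k+\chi(t)+\chi(t^{-1})$. This equals
$-(\kappa-1)+(N-1)t+(1+t)$ in type A, and $-\kappa+Nt+1$ in type C. So
the product is $\Xi^{-1}R/\Pi_t$, and the proposition follows from Step 1
and Lemma~\ref{lem:split}.
\end{proof}

\section{The main theorem}

\begin{thm}\label{thm:main}
Let $\g$ be $A_{N-1}^{(1)}$ or $C_N^{(1)}$. Let $\La$ and $M$ be dominant
integral weights of level $k\ge1$ whose difference lies in the root
lattice. Then
\[
K_{\La M}(t)=\sum_{Y\in\Y(\La,M)}t^{c(Y)} .
\]
\end{thm}

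\begin{proof}
In Proposition~\ref{prop:all} we take the coefficient of the monomial
$\prod_by_b^{\,i_b(\mu)-i_b(\la)}$. By \eqref{eq:diff}, the walls that
contribute on the left are those of content $v(d)$, $d\in\Z$. Put
$d_0=v(0)_k$. Since $w-Cv(d)=u\ge0$, Theorem~\ref{thm:cancel} and
Proposition~\ref{prop:reduce} show that the coefficient on the left is
\begin{equation}\label{eq:left}
q^{d_0}\,\Xi^{-1}\sum_dq^d\sum_{Y\in\Y^d_{\la\mu}}t^{c(Y)} .
\end{equation}

On the right, the terms of \eqref{eq:den} that contribute are those with
$\pi_{i_b}=i_b(\la)$ for all $b$. Let $\pi^\la$ be the vector with these
entries and with $\pi^\la_{\bar\mu_a}=\bar\la_a$. We claim that
\begin{equation}\label{eq:claim}
\begin{gathered}
\pi^\la\in\Orb(1,\dots,\kappa),\qquad
\varepsilon(\pi^\la)=(-1)^{|\la|-|\mu|},\\
\deg\pi^\la=\sum_a\bigl(\phi(\la_a-k)-\phi(\mu_a-k)\bigr).
\end{gathered}
\end{equation}
We prove this for all $\la$ that satisfy the inequalities in (A) or (C),
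with no condition on $|\la|$. It is clear for $\la=\mu$. Any two such
vectors are connected by moves $\la_a\mapsto\la_a+1$ and their inverses,
all within this set. So it suffices to examine one move.

Write $\la_a+1=b+ek$ with $1\le b\le k$. Then $e=\lfloor\la_a/k\rfloor$,
and $e=0$ in type C. Since the move is allowed,
$\lceil(\la_a+1-\la_{a'})/k\rceil$ is $0$ for $a'<a$ and $1$ for
$a'\ge a$. Hence $i_b(\la)+eh=\bar\la_a+1$. The move raises $\bar\la_a$
by one, lowers $i_b(\la)$ by one, and fixes the other entries. In other
words, it replaces $(\bar\la_a,\,i_b(\la))$ by
$(i_b(\la)+eh,\ \bar\la_a-eh)$. This preserves the orbit, changes the
sign, and increases the degree by $e=\phi(\la_a+1-k)-\phi(\la_a-k)$. So
\eqref{eq:claim} holds.

For our $\la$ we conclude that $\varepsilon(\pi^\la)=1$ and
$\deg\pi^\la=d_0$; in type C both sides of the last equality are zero.
The contributing vectors $\pi$ are obtained from $\pi^\la$ by replacing
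$\bar\la$ with an arbitrary $l\in\Orb(\bar\la)$. Such a vector has sign
$\varepsilon(l)$ and degree $d_0+\deg l$, and it carries the monomial
$x^{l-\bar\mu}$. By \eqref{eq:K}, the coefficient on the right is
\[
q^{d_0}\,\Xi^{-1}\sum_dK^d_{\la\mu}(t)\,q^d .
\]
Comparing with \eqref{eq:left} completes the proof.
\end{proof}

\begin{example}
Take type A, $k=1$ and $\La=\La_0$. There is one color, and a wall is a
partition. A column with step $m$ has no removable $\delta$ exactly when
its first two riggings equal $m$. Hence
\[
\sum_{d\ge0}K_{\La_0,\La_0-d\delta}(t)\,q^d
=\prod_{i=2}^N\frac1{(t^iq;q)_\infty},
\]
which is the formula of \cite{Vi}.
\end{example}

\begin{example}
Take $A_1^{(1)}$, $\La=2\La_0$ and $M=\La-3\delta$. Then $u=w=(2,0)$ and
$v=(3,3)$. There are five reduced rigged walls.
\[
\begin{array}{lll}
\text{columns}&\text{nonzero riggings}&\text{charge}\\ \hline
(3,3)&f_1=(3,3)&6\\
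(2,2),(1,1)&f_1=f_2=(1,1)&4\\
(3,2),(0,1)&f_1=(1,1)&4\\
(1,1),(1,1),(1,1)&f_3=(1,1)&2\\
(2,1),(1,1),(0,1)&\text{none}&2
\end{array}
\]
So $K_{\La M}(t)=2t^2+2t^4+t^6$. The defining alternating sum gives the
same value:
\[
(t+4t^2+4t^3+3t^4+t^5+t^6)-(t+2t^2+3t^3+t^4+t^5)-t^3 .
\]
\end{example}

\begin{example}
Type C at level $1$ and type A at level $2$ have the same matrix $C$,
with all $n_b$ equal to $2$ and to $1$ respectively. Their walls are the
same, and their weights \eqref{eq:Phi} differ by $t\mapsto t^2$. Take
$\la=\mu=(1^i,0^{N-i})$ with $0\le i<N$. Theorem~\ref{thm:main} and
Proposition~\ref{prop:reduce} give
\[
\sum_dK^{C_N^{(1)}}_{\La_i,\,\La_i-d\delta}(t)\,q^d
=\frac1{(t^2q;q)_\infty}
\sum_dK^{A_{N-1}^{(1)}}_{\La_0+\La_i,\,\La_0+\La_i-d\delta}(t^2)\,q^d .
\]
\end{example}

\end{document}
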